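# Projective planes and the prime spectra of normal local rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** The prime ideals of a ring, ordered by inclusion, form an incidence geometry. Many algebraic varieties are known to be determined by this geometry. We consider the corresponding problem for local rings, which need not be of finite type over a field and need not contain one.

We prove that every isomorphism between the spectra of two normal excellent local domains of characteristic zero and dimension at least four is induced by a unique isomorphism of their completions. In particular, a complete such ring is determined by its partially ordered set of primes. Mixed characteristic is included.

The proof finds projective planes over local rings inside the spectrum and recovers their coordinate rings. These coordinates are then assembled along a surface through the closed point.

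## 1. Introduction

The lines of a projective plane remember the field from which the plane was built. The same holds for planes over local rings, and in that setting the geometry also remembers nilpotent elements. In this paper we use this fact to study the geometry formed by the prime ideals of a Noetherian ring.

How much the topological space of a scheme knows about the scheme is the question which opens [Kol]. In commutative algebra, the comparison of the prime spectra of different rings goes back to a question of Kaplansky and is surveyed in [WW]. The spectrum can know very little: all affine surfaces over finite fields are homeomorphic [Wie].

For varieties there are strong positive results. Building on Lieblich and Olsson [LO], Kollár [Kol] showed that a normal projective variety of dimension at least four in characteristic zero is determined by its topological space. Further cases are in [KLOS]. Castle and O'Gorman [CO] have since treated quasi-projective varieties over uncountable algebraically closed fields of any characteristic.

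These theorems concern schemes of finite type over a field, and their proofs use algebraic families of subvarieties over that field. We know of no earlier reconstruction theorem for local rings. As far as we know, it was open whether the spectrum of a complete normal local ring, of however large a dimension, determines its residue field or its regularity. We prove the following.

**Main Theorem.** *Let $R$ and $R'$ be normal excellent local domains of characteristic zero, with $\dim R\ge 4$. Let $\varphi:\operatorname{Spec}R\to\operatorname{Spec}R'$ be an isomorphism of partially ordered sets. Then there is a unique ring isomorphism $\sigma:\widehat R\to\widehat{R'}$ such that*
$$\sigma(\mathfrak p\widehat R)=\varphi(\mathfrak p)\widehat{R'}\quad\text{for every prime }\mathfrak p\text{ of }R.$$

The residue fields are arbitrary. The statement fails in dimension two, in positive characteristic, and without normality. We do not settle dimension three.

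The idea we take from Kryftis's thesis [Kry] is to do projective geometry over local rings and to read a ring homomorphism off a morphism of planes. Such planes were studied by Klingenberg [Kli], and a fundamental theorem of projective geometry over commutative rings is in [OS]. If an ideal $I$ of a local ring $A$ is generated by a regular sequence of length three, then $I/I^2$ defines a plane over $A/I$. We show that the spectrum sees this plane, although $A/I$ is usually not reduced.

Two further ideas are borrowed. The classical fundamental theorem is applied to linear systems in [LO]. Our test for scheme-theoretic incidence is a local form of the linkage of divisors in [Kol].

In Section 2 we show that $\varphi$ preserves membership in suitable ideals with two generators. In Section 3 we deduce that $\varphi$ induces morphisms of projective planes, and we introduce coordinates. In Section 4 we glue the coordinates to a homomorphism $\widehat R\to\widehat{R'}$. In Section 5 we prove that it is the required isomorphism. Section 6 gives consequences and examples.

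Rings are commutative and Noetherian, and a domain has characteristic zero if it contains $\mathbb Z$. We write $a\sim b$ when $a$ is a unit multiple of $b$. In a local ring this is equivalent to $(a)=(b)$. We use the following properties of excellent rings [EGA, 7.8]:

- regular loci are open, and normalizations of reduced rings are finite;
- the completion of a normal or reduced local ring is again normal or reduced;
- a local domain is catenary, and its completion is equidimensional.

## 2. Incidence

In this section we show that $\varphi$ preserves the relation $f\in(g,h)$. At first sight the spectrum only sees the radical of $(g,h)$. The rest is detected by asking which divisors on two hypersurfaces are cut out by a common function.

### 2.1 Local equations

We fix $R$, $R'$ and $\varphi$ as in the Main Theorem. We write $\mathfrak m,\mathfrak m'$ for the maximal ideals, $d$ for the dimension, and $\mathfrak p'$ for $\varphi(\mathfrak p)$. The map $\varphi$ preserves heights and is a homeomorphism. It acts on Weil divisors through its action on the primes of height one.

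**Definition 2.1.** A prime $\mathfrak p$ is *regular* if both $R_{\mathfrak p}$ and $R'_{\mathfrak p'}$ are regular local rings. It is *ordinary* if, in addition, both rings contain $\mathbb Q$. We use the same words for $\mathfrak p'$.

Both conditions define non-empty open sets. The non-regular primes form a closed set of codimension at least two.

Let $\mathfrak p$ be regular, so that both local rings are factorial. For non-zero $f\in R_{\mathfrak p}$, let $f'\in R'_{\mathfrak p'}$ denote an element with divisor $\varphi(\operatorname{div}f)$. It is unique up to a unit. This construction is a bijection on classes of associates, and it is compatible with localization. It satisfies $(fg)'\sim f'g'$ and $V(f')=\varphi(V(f))$.

### 2.2 Linked divisors

In this subsection $S$ is a regular local ring of dimension three, and $P$ is a prime of $S$ of height two.

**Definition 2.2.**

1. A non-unit $t\in S$ is *admissible* if it is squarefree, all its prime factors lie in $P$, and $S/(t)$ is regular at every prime of height one other than $P/(t)$.
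2. A non-unit $f\notin P$ is *minimal on $t$* if every non-unit $w$ with $V(t,w)\subseteq V(t,f)$ satisfies $V(t,w)=V(t,f)$.
3. Two elements $f_1,f_2$ are *linked along $(g,h)$* if there is $w\in S$ with $V(g,w)=V(g,f_1)$ and $V(h,w)=V(h,f_2)$.

The zero sets of the non-zero elements of $S$ are the finite unions of prime divisors. Hence the last two notions depend only on $\operatorname{Spec}S$ and the zero sets involved.

**Lemma 2.3.** *Let $g,h$ be admissible, let $f_1$ be minimal on $g$, and let $f_2$ be minimal on $h$. Then $f_1,f_2$ are linked along $(g,h)$ if and only if*
$$f_1^m\equiv uf_2^n \pmod{(g,h)}$$
*for some unit $u$ and some $m,n\geq 1$.*

*Proof.* If $f_1^m-uf_2^n=\alpha g+\beta h$, then $w=f_1^m-\alpha g$ links $f_1$ and $f_2$.

Conversely, let $w$ link them. The ring $A=S/(g)$ is Cohen–Macaulay, and $f_1$ is not a zero divisor in it. So the associated primes of any power of $f_1$ in $A$ are the minimal primes $\mathfrak r$ of $f_1$. These differ from $P/(g)$, so each $A_{\mathfrak r}$ is a discrete valuation ring.

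Let $b/a$ be the least of the positive numbers $v_{\mathfrak r}(w)/v_{\mathfrak r}(f_1)$. Then $w^a=u_1f_1^b$ for some $u_1\in A$. The zero set of $u_1$ lies in $V(g,f_1)$ and omits a prime at which the minimum is attained. By minimality of $f_1$, the element $u_1$ is a unit.

In the same way, $w^c\equiv u_2f_2^e$ modulo $h$ for a unit $u_2$ and some $c,e\ge1$. Comparing the two expressions for $w^{ac}$ modulo $(g,h)$ gives the congruence. ∎

### 2.3 Choosing a prime of height three

Minimal elements need not be available at the closed point. They are available at a general point of height three.

**Lemma 2.4.** *Let $P$ be an ordinary prime of $R$ of height two. Let $g,h,k\in P$ be squarefree in $R_P$, and suppose that $(g,k)R_P$ is $P$-primary. Choose $g',h',k'\in R'_{P'}$ to lie in $R'$. Then there is an ordinary prime $\mathfrak q\supset P$ of height three such that $S=R_{\mathfrak q}$ and $S'=R'_{\mathfrak q'}$ have the following properties.*

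1. *The elements $g,h,k$ are admissible in $S$. The elements $g',h',k'$ are admissible in $S'$, and they correspond to $g,h,k$ there.*
2. *The ideals $(g,k)S$ and $(g,h,k)S$ are $P$-primary, and $(g',k')S'$ is $P'$-primary.*
3. *The ring $S/PS$ is a discrete valuation ring. Every $f\in S$ which maps to a uniformizer is minimal on each of $g,h,k$.*

*Proof.* Since $\dim R/P\geq2$, there are infinitely many primes of height three above $P$. A proper closed subset of $V(P)$ contains only finitely many of them. It is therefore enough to show that each requirement holds outside such a subset.

For (1) and (2), we avoid the non-ordinary primes and the closures of finitely many further primes, on either side. These further primes are:

- the components of the three divisors which do not pass through $P$;
- the primes of height two other than $P$ at which one of the three reduced hypersurfaces is singular;
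- the associated primes of the ideals in (2) which are not contained in $P$, respectively $P'$.

For (3), we first avoid the singular locus of $R/P$. Let $t$ be one of $g,h,k$. Replace $\operatorname{Spec}R$ by an affine neighbourhood of $P$ on which $R/(t)$ is reduced, and let $N$ be the normalization of $R/(t)$.

The primes $\mathfrak P$ of $N$ above $P$ have height one, so $N$ is regular at them. Each finite extension $R/P\subseteq N/\mathfrak P$ is generically étale, because its generic characteristic is zero. We avoid the image of the singular locus of $N$ and the branch loci of these extensions. We also avoid the images of the components of $V(PN)$ which do not dominate $V(P)$.

Let $\mathfrak n$ be a prime of $N$ above $\mathfrak q$. It contains some $\mathfrak P$. The ring $N_{\mathfrak n}$ is regular, and $N_{\mathfrak n}/\mathfrak P$ is a discrete valuation ring with uniformizer $f$. Hence $f\notin\mathfrak n^2N_{\mathfrak n}$, and $f$ is a prime element of $N_{\mathfrak n}$.

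Let $w\in S$ be a non-unit with $V(t,w)\subseteq V(t,f)$. Then $w\sim f^e$ in $N_{\mathfrak n}$, and $e\geq1$ because $w\in\mathfrak nN_{\mathfrak n}$. This holds for every $\mathfrak n$. Therefore $V(t,w)=V(t,f)$. ∎

### 2.4 Preservation of incidence

**Lemma 2.5.** *Let $P$ be ordinary of height two. Let $g,h,k$ be squarefree non-units of $R_P$, with $g,k$ coprime. Then $h\in(g,k)$ if and only if $h'\in(g',k')$.*

*Proof.* By symmetry it is enough to assume $h'\in(g',k')$ and prove $h\in(g,k)$. Clear denominators and take $S,S'$ from Lemma 2.4. Since $(g',k')S'$ is $P'$-primary, we have $(g',h')\subseteq(g',k')$ in $S'$.

Choose $f\in S$ mapping to a uniformizer of $S/PS$. Put $f_1=f$ and $f_2=f+h$. Both are minimal on $g$, $h$ and $k$, and $w=f$ links them along $(g,h)$.

Hence $f_1',f_2'$ are minimal on $g',h',k'$ and are linked along $(g',h')$. By Lemma 2.3 they satisfy a congruence modulo $(g',h')$, and so also modulo $(g',k')$. Thus they are linked along $(g',k')$. It follows that $f_1,f_2$ are linked along $(g,k)$.

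By Lemma 2.3 again, in $B=S/(g,k)$ we have
$$f^m=u(f+h)^n$$
with $u$ a unit. Reduction modulo $P$ shows that $m=n$.

In $B$, the element $f$ is not a zero divisor and $h$ is nilpotent. In $B[1/f]$ we have $(1+h/f)^n=u^{-1}$, so $u^{-1}=1+\nu$ with $\nu\in B$ nilpotent. In a $\mathbb Q$-algebra, a unipotent element has a unique unipotent $n$-th root, given by the binomial series. Therefore $1+h/f\in B$. That is, $h=fb$ for some $b\in B$.

By Lemma 2.4(2), $f$ is not a zero divisor in $B/(h)$. So $b=ch$ for some $c\in B$. Then $(1-fc)h=0$, and hence $h=0$ in $B$. ∎

The next lemma allows us to remove the squarefree hypothesis.

**Lemma 2.6.** *Let $g,h$ be coprime non-units of a two-dimensional regular local ring containing $\mathbb Q$, and let $f\ne0$. For all but finitely many $c\in\mathbb Q$, the element $g+ch$ is squarefree and coprime to $f$.*

*Proof.* We may work in the completion $\kappa[[s,t]]$. A prime element divides $g+ch$ for at most one $c$. This proves the second assertion.

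Since $g/h\notin\kappa$, one of the two partial derivatives $\partial$ satisfies $h\,\partial g-g\,\partial h\neq0$. A repeated factor of $g+ch$ divides this non-zero element. This proves the first assertion. ∎

**Definition 2.7.** Let $\mathfrak p$ be regular. A regular sequence $g,h$ in $R_{\mathfrak p}$ is an *ordinary pair* if all the minimal primes of $(g,h)$ are ordinary.

If $\mathfrak p$ itself is ordinary, then every regular sequence of length two in $R_{\mathfrak p}$ is an ordinary pair.

**Proposition 2.8.** *Let $g,h$ be an ordinary pair in $R_{\mathfrak p}$, and let $f\neq0$. Then $f\in(g,h)$ if and only if $f'\in(g',h')$.*

*Proof.* Both ideals are unmixed. We may therefore assume that $\mathfrak p$ is ordinary of height two.

*Step 1: $g$ is squarefree and coprime to $f$.* We may assume that $f$ is a non-unit. Write $f=\pi_1\cdots\pi_r$ as a product of primes. By Lemma 2.6, we can choose $\tilde\pi_i=\pi_i+c_ig$ so that $\tilde f=\prod\tilde\pi_i$ is squarefree.

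Since $(g,\pi_i)=(g,\tilde\pi_i)$, Lemma 2.5 gives $(g',\pi_i')=(g',\tilde\pi_i')$. Multiplying, we obtain $(g,f)=(g,\tilde f)$ and $(g',f')=(g',\tilde f')$. We replace $h$ by a squarefree element in the same way. The claim now follows from Lemma 2.5.

*Step 2: the general case.* Choose a non-zero $c\in\mathbb Q$ such that $g_1=g+ch$ is squarefree and coprime to $f$. Then $(g_1,h)=(g,h)$. By Step 1, $f\in(g,h)$ if and only if $f'\in(g_1',h')$. It remains to prove that $(g_1',h')=(g',h')$.

Step 1 gives $g'\in(g_1',h')$. For the other inclusion, choose $g_2$ such that $g_2'=g'+c'h'$ is squarefree and coprime to $g_1'$, with $c'\in\mathbb Q$ non-zero. We apply Step 1 twice:

- from $g'\in(g_2',h')$ we get $g\in(g_2,h)$;
- from $g_2'\in(g_1',h')$ we get $g_2\in(g_1,h)=(g,h)$.

Thus $(g_2,h)=(g,h)$, and this ideal contains $g_1$. One more application of Step 1 gives $g_1'\in(g_2',h')=(g',h')$. ∎

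In particular, if two ordinary pairs generate the same ideal, then so do the corresponding pairs on the other side.

## 3. Introducing coordinates

An ordinary pair $x,y$ spans a line, whose points $x+ay$ have a coordinate $a$. In this section we show that $\varphi$ acts on this coordinate by a ring homomorphism. To do so we place the line in a plane.

### 3.1 Morphisms of planes over local rings

Let $\Lambda$ be a local ring. A *point* of the plane $\mathbb P(\Lambda)$ is a vector in $\Lambda^3$ with an invertible coordinate, taken up to unit multiples. Three points are *non-collinear* if they form a basis. Two points are *apart* if they are part of a basis. In that case the *line* joining them consists of the points in their span.

The following is the part of [Kry, §§2.7–2.8] that we need. We include its proof.

**Lemma 3.1.** *Let $F$ be a map from the points of $\mathbb P(\Lambda)$ to the points of $\mathbb P(\Lambda')$, where $\Lambda,\Lambda'$ are local rings. Suppose that:*

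1. *$F$ preserves non-collinear triples;*
2. *$F$ maps the line joining two points that are apart into the line joining their images;*
3. *$F$ fixes $e_1=[1:0:0]$, $e_2=[0:1:0]$, $e_3=[0:0:1]$ and $[1:1:1]$.*

*Then there is a ring homomorphism $\theta:\Lambda\to\Lambda'$ with $F[1:a:0]=[1:\theta(a):0]$ for all $a$.*

*Proof.* By the hypotheses, there are maps $\theta_1,\theta_2,\theta_3$ with
$$F[1:a:0]=[1:\theta_1a:0],\quad F[1:0:b]=[1:0:\theta_2b],\quad F[0:1:m]=[0:1:\theta_3m].$$
The point $[1:a:b]$ lies on the line joining $[1:a:0]$ to $e_3$, and on the line joining $[1:0:b]$ to $e_2$. So its image is $[1:\theta_1a:\theta_2b]$.

The point $[1:a:a]$ lies on the line joining $e_1$ to $[1:1:1]$. Hence $\theta_1=\theta_2$. Call this map $\theta$, and note that it fixes $0$ and $1$.

The point $[1:a:ma+c]$ lies on the line joining $[1:0:c]$ to $[0:1:m]$. Therefore
$$\theta(ma+c)=\theta_3(m)\theta(a)+\theta(c).$$
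Taking $a=1$ and $c=0$ gives $\theta_3=\theta$. The same identity now shows that $\theta$ is a ring homomorphism. ∎

We shall often use the fact that three points fix the coordinate on a line.

**Lemma 3.2.** *Let $\xi,\eta$ be a regular sequence in a local ring $B$, and put $J=(\xi,\eta)$. Suppose that $x,y,a,b\in B/J^2$ satisfy*
$$x\sim\xi,\qquad y\sim\eta,\qquad x+y\sim\xi+\eta,\qquad x+ay\sim\xi+b\eta .$$
*Then $a\equiv b$ modulo $J$.*

*Proof.* The module $J/J^2$ is free over $B/J$ with basis $\xi,\eta$. Comparing coefficients shows first that the four units implicit in the hypotheses agree modulo $J$, and then that $a\equiv b$. ∎

### 3.2 Matched pairs

Let $\mathfrak p$ be regular, and put $A=R_{\mathfrak p}$ and $A'=R'_{\mathfrak p'}$.

**Definition 3.3.** An ordinary pair $x,y$ in $A$ is *matched* with a pair $\xi,\eta$ in $A'$ if
$$x'\sim\xi,\qquad y'\sim\eta,\qquad (x+y)'\sim\xi+\eta .$$

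Every ordinary pair, on either side, has a match. Indeed, by Proposition 2.8, any two of $x',y',(x+y)'$ generate the same ideal. So $(x+y)'=\alpha x'+\beta y'$ with $\alpha,\beta$ units, and we take $\xi=\alpha x'$ and $\eta=\beta y'$.

Fix matched pairs, and put $J=(x,y)$ and $J'=(\xi,\eta)$. For $a\in A$ we have $(x+ay,y)=J$. By Proposition 2.8, it follows that
$$(x+ay)'\sim\xi+b\eta\quad\text{for some }b\in A'.$$
By Lemma 3.2, the class of $b$ modulo $J'$ is unique. We call it $\theta(a)$. The resulting map
$$\theta:A\to A'/J'$$
is compatible with localization at the primes containing $J$.

**Proposition 3.4.** *The map $\theta$ is a ring homomorphism.*

*Proof.* First suppose that $\mathfrak p$ is ordinary of height three. Choose $z$ such that $x,y,z$ is a regular sequence. Choose $\zeta$ such that $x+y,z$ is matched with $\xi+\eta,\zeta$. This is possible after multiplying any match by a unit.

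Put $I=(x,y,z)$ and $I'=(\xi,\eta,\zeta)$. Both ideals have height three. So $I/I^2$ and $I'/I'^2$ are free of rank three over $A/I$ and $A'/I'$, with the displayed bases. Call an element of $I$ *primitive* if it belongs to a triple of generators. The primitive elements represent the points of $\mathbb P(A/I)$.

*(i) If $f,g,h$ generate $I$, then $f',g',h'$ generate $I'$.*

Any generating triple is obtained from $x,y,z$ by multiplying generators by units and by moves of the form $f\mapsto f+ag$. This is because $\mathrm{GL}_3$ of a local ring is generated by diagonal and elementary matrices. Such a move does not change $(f,g)$. By Proposition 2.8, it does not change $(f',g')$.

*(ii) If $f,g,h$ generate $I$ and $w\in(f,g)+I^2$ is primitive, then $w'\in(f',g')+I'^2$.*

Write $w=w_1+ch^2$ with $w_1=af+bg$. One of $a,b$ is a unit, so $w_1,h^2$ is a regular sequence. By Proposition 2.8, we have $w_1'\in(f',g')$ and $w'\in(w_1',h'^2)$.

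*(iii) The point represented by $f'$ depends only on the point represented by $f$.*

Suppose that $w\equiv uf$ modulo $I^2$, with $u$ a unit. Extend $f$ to generators $f,g,h$. By (ii), the class of $w'$ lies both in the span of $f',g'$ and in the span of $f',h'$. By (i), it is a unit multiple of the class of $f'$.

Thus $f\mapsto f'$ defines a map $\mathbb P(A/I)\to\mathbb P(A'/I')$. It satisfies the first two hypotheses of Lemma 3.1 by (i) and (ii). It satisfies the third by the choice of $\xi,\eta,\zeta$. It sends $[1:a:0]$ to $[1:\theta(a):0]$. Hence $\theta$ is a ring homomorphism modulo $(\xi,\eta,z')$.

We may replace $z$ by $z^n$ for any $n$. By Krull's intersection theorem, $\theta$ is a ring homomorphism.

Now let $\mathfrak p$ be any regular prime. The ring $A'/J'$ embeds in the product of its localizations at its minimal primes. So we may assume that $\mathfrak p$ is ordinary of height two. Given $a_1,a_2\in A$, there is an open neighbourhood of $\mathfrak p$ on which $a_1,a_2$ and the two pairs are defined, and on which the pairs are matched. Since $\dim R/\mathfrak p\geq2$, this neighbourhood contains an ordinary prime of height three above $\mathfrak p$. The first case, applied there, shows that $\theta$ respects the sum and the product of $a_1$ and $a_2$. Finally, $\theta(1)=1$ by Definition 3.3. ∎

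**Lemma 3.5.**

1. *If $x,ay$ is an ordinary pair, then $\theta(a)\sim a'$ in $A'/J'$.*
2. *The map $\theta$ vanishes on $J$. It depends only on $\xi,\eta$, and not on the match $x,y$.*
3. *If $\mathfrak p$ has height two, then $\theta(a)\sim a'$ for every non-zero $a$.*
4. *Let $\theta_1:A\to A'/J_1'$ be defined by another ordinary pair, with $J_1'\subseteq J'^2$. Then $\theta_1\equiv\theta$ modulo $J'$.*

*Proof.* (1) Let $b$ be as in the definition of $\theta(a)$. Since $(x,x+ay)=(x,ay)$, Proposition 2.8 gives $(\xi,b\eta)=(\xi,a'\eta)$. As $\eta$ is not a zero divisor modulo $\xi$, we get $(\xi,b)=(\xi,a')$.

(2) We have $\theta(y)=0$ by (1), and $\theta(x)=0$ because $x+xy\sim x$.

Any other match has the form $ux,vy$ with $u,v$ units and $ux+vy\sim x+y$. Comparing coefficients gives $u\equiv v$ modulo $J$. The map defined by the new match is $a\mapsto\theta(av/u)=\theta(a)$.

(3) Both sides are multiplicative, so we may assume that $a$ is prime. If $a$ does not divide $x$, we apply (1). Otherwise $a$ is coprime to $y$. By Lemma 2.6, some $a+cy$ is coprime to $x$. Then $\theta(a)=\theta(a+cy)\sim(a+cy)'$. Moreover, $((a+cy)',\eta)=(a',\eta)$ by Proposition 2.8.

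(4) It is enough to check the congruence at the minimal primes of $J'$, and these are also minimal over $J_1'$. So we may assume that $\mathfrak p$ has height two. By (3), modulo $J'^2$ we have
$$\theta_1(x)\sim\xi,\quad\theta_1(y)\sim\eta,\quad\theta_1(x)+\theta_1(y)\sim\xi+\eta,\quad \theta_1(x)+\theta_1(a)\theta_1(y)\sim\xi+b\eta,$$
where $b$ is as in the definition of $\theta(a)$. Now apply Lemma 3.2. ∎

## 4. Constructing the homomorphism

The coordinates of Section 3 are defined only at regular primes, and the closed point may be singular. In this section we glue them along a surface which meets the singular locus only at the closed point. We then extend them across that point.

We use the following theorem of Faltings [Fal] on formal functions, in the form given in [Sta].

**Theorem 4.1.** *Let $(B,\mathfrak n)$ be a complete local domain of dimension $d$, and let $\mathfrak y\subseteq\mathfrak n$ be an ideal generated by at most $d-2$ elements. Put $U=\operatorname{Spec}B\setminus\{\mathfrak n\}$. Then the natural map*
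$$\varinjlim_V\Gamma(V,\mathcal O)\longrightarrow\varprojlim_n\Gamma(U,\mathcal O/\mathfrak y^n\mathcal O)$$
*is an isomorphism, where $V$ runs over the open neighbourhoods of $V(\mathfrak y)\cap U$ in $U$.*

By Krull's height theorem, every prime divisor of $B$ meets $V(\mathfrak y)\cap U$. So the complement of each $V$ has codimension at least two. If $B$ is normal, the left-hand side is therefore $B$.

We say that an element *avoids* a set of primes if it lies in none of them. We record a simple observation for later use.

**Remark 4.2.** Let $\Sigma$ be a finite set of primes of $R$, and let $c\in\mathfrak m$ avoid $\Sigma$. The powers of $c$ are pairwise distinct modulo each member of $\Sigma$. Hence, for any $a\in R$, the element $a+c^M$ avoids $\Sigma$ for all large $M$.

**Proposition 4.3.** *There are a local homomorphism $\tau:\widehat R\to\widehat{R'}$ and a finite set $\Sigma$ of primes of $R$ of height two with the following property. If $a\in R$ avoids $\Sigma$, then $\varphi(\operatorname{div}a)$ is the divisor of an element $a'\in R'$, and $\tau(a)\sim a'$.*

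*Proof.* Let $Z\subset\operatorname{Spec}R'$ be the set of non-regular primes, so that $\dim Z\leq d-2$. The primes at which $R$ or $R'$ has positive residue characteristic form a proper closed set. Choose a non-zero $\varpi\in\mathfrak m'$ which vanishes on it.

By prime avoidance, choose $\xi_1,\dots,\xi_{d-2}\in\mathfrak m'$ such that:

- the ideal $(\xi_1,\xi_2,\varpi)$ has height three;
- the set $Y=V(\xi_1,\dots,\xi_{d-2})$ has dimension two;
- the intersection $Y\cap Z$ is contained in $\{\mathfrak m'\}$.

Let $\Sigma$ be the preimage under $\varphi$ of the set of minimal primes of $(\xi_1,\varpi)$. In what follows, $n$ runs over the powers of $2$.

**Gluing the coordinates.** Let $\mathfrak p'$ be a point of $W=V(\xi_1,\xi_2)\setminus Z$. The minimal primes of $(\xi_1,\xi_2)$ inside $\mathfrak p'$ are regular and do not contain $\varpi$. So $\xi_1^n,\xi_2^n$ is an ordinary pair in $R'_{\mathfrak p'}$. By Proposition 3.4 and Lemma 3.5(2), it determines a ring homomorphism
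$$\theta_{n,\mathfrak p}:R\to R'_{\mathfrak p'}/(\xi_1^n,\xi_2^n).$$

For $a\in R$, the element $\theta_{n,\mathfrak p}(a)$ is characterized by finitely many equalities of divisors at $\mathfrak p'$. These equalities continue to hold on a neighbourhood of $\mathfrak p'$. Hence the germs $\theta_{n,\mathfrak p}(a)$ form a section of $\mathcal O/(\xi_1^n,\xi_2^n)$ over $W$. By Lemma 3.5(4), the sections for $2n$ and $n$ are compatible.

Reduce these sections modulo $\mathfrak y_n=(\xi_1^n,\dots,\xi_{d-2}^n)$, and restrict them to $Y\setminus\{\mathfrak m'\}\subseteq W$. Then pull them back to the punctured spectrum $U$ of $\widehat{R'}$. The ideals $\mathfrak y_n$ are cofinal with the powers of $\mathfrak y_1$, and $\widehat{R'}$ is normal. Theorem 4.1 therefore gives a ring homomorphism
$$\tau:R\longrightarrow\varprojlim_n\Gamma(U,\mathcal O/\mathfrak y_n\mathcal O)=\widehat{R'}.$$

**The divisor of $\tau(a)$.** Let $a$ avoid $\Sigma$, and let $\mathfrak d\subseteq R'$ be the divisorial ideal of $\varphi(\operatorname{div}a)$.

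Every minimal prime of $\xi_1$ lies in a minimal prime of $(\xi_1,\varpi)$. So $V(\mathfrak d)$ and $V(\xi_1)$ have no common component. No component of their intersection lies in $V(\varpi)$, since its generic point would then be a minimal prime of $(\xi_1,\varpi)$. Thus Lemma 3.5(1) applies to $a$ at every point of $W$.

It follows that, at every point of $V(\mathfrak y_1)\cap U$, the ideals $\tau(a)\widehat{R'}$ and $\mathfrak d\widehat{R'}$ agree modulo every $\mathfrak y_n$. By Krull's intersection theorem they agree at each such point. In particular, $\tau(a)\neq0$.

Both ideals are divisorial, and every prime divisor of $\widehat{R'}$ meets $V(\mathfrak y_1)\cap U$. Hence $\mathfrak d\widehat{R'}=\tau(a)\widehat{R'}$. By faithful flatness, $\mathfrak d$ is principal. A generator $a'$ satisfies $\tau(a)\sim a'$.

**Extending to the completion.** If $a\in\mathfrak m$ avoids $\Sigma$, then $\tau(a)$ is a non-unit by the above. By Remark 4.2, every element of $\mathfrak m$ is a difference of two such elements. So $\tau$ is local, and it extends to $\widehat R$. ∎

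## 5. The isomorphism of completions

In this section we show that the homomorphisms constructed from $\varphi$ and $\varphi^{-1}$ are inverse to each other. The following lemma gives both this and the uniqueness.

**Lemma 5.1.** *Let $\Sigma$ be a finite set of non-maximal primes of $R$. Let $\rho$ be a local endomorphism of $\widehat R$ such that $\rho(a)\sim a$ for every non-zero $a\in R$ avoiding $\Sigma$. Then $\rho$ is the identity.*

*Proof.* Fix $a\in R$ and $N\geq1$. Choose a non-zero $y\in\mathfrak m^N$ avoiding $\Sigma$. Choose $c\in\mathfrak m$ avoiding both $\Sigma$ and the minimal primes of $y$.

By Remark 4.2, for large $M\geq N$ and $x=c^M$, the elements $x$, $x+y$ and $x+ay$ all avoid $\Sigma$. Since $R$ is normal, $x,y$ is a regular sequence in $R$, and hence in $\widehat R$. We have
$$\rho(x)\sim x,\quad\rho(y)\sim y,\quad\rho(x)+\rho(y)\sim x+y,\quad\rho(x)+\rho(a)\rho(y)\sim x+ay.$$
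By Lemma 3.2, $\rho(a)-a\in(x,y)\widehat R\subseteq\mathfrak m^N\widehat R$.

Since $N$ was arbitrary, $\rho$ fixes $R$. By continuity it fixes $\widehat R$. ∎

*Proof of the Main Theorem.* Apply Proposition 4.3 to $\varphi$ and to $\varphi^{-1}$. We obtain local homomorphisms $\sigma:\widehat R\to\widehat{R'}$ and $\sigma':\widehat{R'}\to\widehat R$, with finite sets of primes $\Sigma$ and $\Sigma'$.

**The two homomorphisms are inverse.** Let $a\in R$ avoid $\Sigma\cup\varphi^{-1}(\Sigma')$. Then $\sigma(a)\sim a'$, and $a'$ avoids $\Sigma'$. So $\sigma'\sigma(a)\sim\sigma'(a')\sim a$. By Lemma 5.1, $\sigma'\sigma$ is the identity. By symmetry, so is $\sigma\sigma'$.

**The isomorphism induces $\varphi$.** By symmetry, it is enough to prove that $\sigma(\mathfrak p)\subseteq\mathfrak p'\widehat{R'}$ for every prime $\mathfrak p$. We use descending induction on the height of $\mathfrak p$.

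Suppose first that $\mathfrak p$ lies in no member of $\Sigma$. By prime avoidance and Remark 4.2, $\mathfrak p$ is generated by elements $a$ which avoid $\Sigma$. For each of them, $\sigma(a)\sim a'\in\mathfrak p'$.

Otherwise $\mathfrak p$ has height at most two. The ideal $\mathfrak p'\widehat{R'}$ is radical. Let $\mathfrak P$ be one of its minimal primes, so that $\dim\widehat{R'}/\mathfrak P\geq2$.

For $b\in\mathfrak m'\setminus\mathfrak p'$, let $\mathfrak Q$ be a minimal prime of $\mathfrak P+(b)$. It is not maximal, and its contraction $\mathfrak q'$ to $R'$ strictly contains $\mathfrak p'$. By induction, $\sigma(\mathfrak p)\subseteq\sigma(\mathfrak q)\subseteq\mathfrak Q$.

We can choose $b$ outside any finitely many of these contractions. So we obtain infinitely many such primes $\mathfrak Q$, each of height one over $\mathfrak P$. Their intersection is $\mathfrak P$. Hence $\sigma(\mathfrak p)\subseteq\mathfrak P$, as required.

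**Uniqueness.** Two isomorphisms inducing $\varphi$ differ by an automorphism $\rho$ of $\widehat R$ which preserves every ideal $\mathfrak p\widehat R$. These ideals are radical. So, for non-zero $a\in R$, the divisor of $a$ on $\widehat R$ has the same coefficient at all the minimal primes of a given $\mathfrak p\widehat R$ of height one. Hence $\rho$ preserves this divisor, and $\rho(a)\sim a$. By Lemma 5.1, $\rho$ is the identity. ∎

## 6. Consequences and examples

**Corollary 6.1.** *Let $R$ and $R'$ be complete normal local domains of characteristic zero and dimension at least four. Then ring isomorphisms $R\to R'$ correspond bijectively to order isomorphisms $\operatorname{Spec}R\to\operatorname{Spec}R'$.*

*Proof.* Complete local rings are excellent, so the Main Theorem applies. ∎

For example, let $k,l$ be fields of characteristic zero and let $d\geq4$. The spectra of $k[[x_1,\dots,x_d]]$ and $l[[x_1,\dots,x_d]]$ are isomorphic only if $k\cong l$. Every automorphism of the partially ordered set $\operatorname{Spec}\mathbb Z_p[[x,y,z]]$ comes from a ring automorphism, and this set determines $p$.

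**Corollary 6.2.** *Let $\varphi:X\to X'$ be a homeomorphism between integral normal excellent schemes whose function fields have characteristic zero. For every point $x$ of codimension at least four, $\varphi$ induces an isomorphism $\widehat{\mathcal O}_{X,x}\cong\widehat{\mathcal O}_{X',\varphi(x)}$. In particular, at such points $\varphi$ preserves the residue field, the Hilbert–Samuel function and the depth. It also preserves the properties of being regular, Gorenstein or a complete intersection.*

*Proof.* The map $\varphi$ restricts to an isomorphism between the spectra of the two local rings. All the listed invariants are determined by the completion. ∎

**Examples 6.3.** The following examples show why the hypotheses are there.

1. The spectrum of a two-dimensional local domain is determined by its cardinality. Thus $\mathbb Q[[x,y]]$ and $\mathbb C[[x,y]]$ have isomorphic spectra.
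2. The non-normal ring $\mathbb Q[[t^2,t^3,x,y,z]]$ has the same spectrum as its normalization $\mathbb Q[[t,x,y,z]]$.
3. The ring $\mathbb F_p[[u,v,w,s,t]]/(uv-w^p)$ is normal and singular. It is purely inseparable over the regular ring $\mathbb F_p[[u,v,s,t]]$, so the two rings have isomorphic spectra.

**Remark 6.4.** Dimension three is not covered by our proof. Lemma 2.4 needs infinitely many primes above a given prime of height two, and Section 4 needs a complete intersection surface of codimension at least two. We also leave open the version of the theorem in positive characteristic, where one can only hope for an isomorphism of perfections. For rings which are not complete, the theorem determines the completion and makes no claim that the rings themselves are isomorphic.
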